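\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,fullpage}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Tagged Particle Process out of Equilibrium]{Tagged Particle Process in Continuum out of Equilibrium}
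\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scaling limit of tagged particles in the system
\[
dx_i(t)=-\sum_{j\ne i}\nabla\phi\big(x_i(t)-x_j(t)\big)\,dt+\sqrt2\,dB_i(t)
\]
away from equilibrium, on a torus of side $L\to\infty$ in dimension $d\ge2$. The density is of order one and the pair potential is not rescaled. The potential is smooth, non-negative and of finite range. The initial density is any smooth positive profile in the classical domain of convergence of the Mayer series. We prove that, in the diffusive scaling, randomly chosen particles converge to independent diffusions with generator
\[
\mathcal A_tG=\frac1\rho\Div(\rho\,S\,\nabla G)-\frac{\nabla P(\rho)}{\rho}\cdot\nabla G .
\]
Here $P$ is the pressure, $\rho$ solves $\partial_t\rho=\Delta P(\rho)$, and $S$ is the equilibrium self-diffusion matrix at the local density. The proof rests on two further results. The first bounds the entropy relative to local equilibrium by $L^{d-2+o(1)}$. The second is a decomposition of the vector fields over the environment of the tagged particle into gradients, curls and $d$ explicit fields.
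\end{abstract}

\maketitle

\section{Introduction}

Let $N$ particles move on the torus $\T_L=\R^d/L\mathbb Z^d$, $d\ge2$, according to
\begin{equation}\label{sde}
dx_i(t)=-\sum_{j\ne i}\nabla\phi\big(x_i(t)-x_j(t)\big)\,dt+\sqrt2\,dB_i(t),
\end{equation}
with independent Brownian motions $B_i$. The generator is
\[
\mathcal L=\sum_i(\Delta_i-\nabla_iE\cdot\nabla_i),\qquad E=\sum_{i<j}\phi(x_i-x_j).
\]
The number $N$ is of order $L^d$ and $\phi$ does not depend on $L$. Each particle therefore feels a force of order one from a few neighbours, and there is no mean field. The tagged particle problem asks for the limit of a single rescaled trajectory $X_i(t)=L^{-1}x_i(L^2t)$.

In equilibrium and in infinite volume the limit is a Brownian motion with covariance $2S$, where $S$ is the \emph{self-diffusion matrix}. This goes back to Guo and Papanicolaou \cite{GP87}, who treated smooth non-negative potentials of finite range, and to \cite{KV86, DFGW89, Os98}. For singular potentials, Fattler and Grothaus \cite{FG11} constructed the tagged particle together with its environment, and the invariance principle for their process is proved in \cite{CFG13}. All these results use that the environment seen from the tagged particle is stationary and reversible.

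Out of equilibrium this is lost. The evolution of the density was derived by Varadhan \cite{Va91} for $d=1$; see \cite{Uc00} for higher dimensions. The density, however, does not determine the motion of the individual particles. For the symmetric exclusion process that motion was found by Rezakhanlou \cite{Re94}, building on Quastel's theorem on the diffusion of colour \cite{Qu92}. One-dimensional lattice models are treated in \cite{JL06, JLS09}. In continuum there are results for one-dimensional Brownian motions which interact through their collision local times \cite{Gr99, Se15}. All these models have product or Poisson invariant measures. To our knowledge, the non-equilibrium limit of a tagged particle of \eqref{sde} has not been obtained in dimension $d\ge2$ for any $\phi\ne0$. We obtain it here for smooth non-negative potentials of finite range, in the gas phase.

We first describe the result and the difficulty informally. Let $z(t,y)$ be the activity belonging to the macroscopic density $\rho(t,y)$, and let $\lambda=\log z$. The hydrodynamic equation is
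\begin{equation}\label{hydro}
\partial_t\rho=\Div(\rho\nabla\lambda)=\Delta P(\rho),
\end{equation}
so the fluid moves with velocity $-\nabla\lambda$. A tagged particle should be carried along with this velocity and should diffuse relative to the fluid with the matrix $S(z)$. This suggests the generator
\begin{equation}\label{gen}
\mathcal A_tG=\rho^{-1}\Div\big(\rho\,S(z)\nabla G\big)-\nabla\lambda\cdot\nabla G .
\end{equation}
On the microscopic level the drift of $X_i$ in a direction $e\in\R^d$ is of order $L$. It equals $L\Div_Ee$, where $\Div_EJ=e^{E}\Div(e^{-E}J)$ and $e$ is read as the vector field which moves particle $i$ only. Let $W=\sum_{j\ne i}\phi(x_i-x_j)$. We shall prove that, up to an arbitrarily small error,
\begin{equation}\label{informal}
e=\text{a gradient}+\text{a curl}+\frac\rho z\,e^{W}S(z)e .
\end{equation}
The gradient is absorbed by a corrector, and the curl has no divergence. The last field is divergence free for constant $z$, because $e^We^{-E}$ does not depend on $x_i$. When $z$ varies slowly, it produces the first term of \eqref{gen}.

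The factor $e^W$ is exponentially large in crowded regions, whereas entropy controls only the square of the local particle number. So this factor has to be cut off. The resulting error is $L$ times the fraction of particles which sit in crowded regions. It reflects a real obstacle: a thin dense wall could stop the tagged particles without being visible in the density profile, and such a wall costs an entropy of surface order only. The usual bound $o(L^d)$ on the entropy relative to local equilibrium does not exclude it. We need a bound below $L^{d-1}$.

For this we use Yau's relative entropy method \cite{Ya91} and follow the plan by which Jara and Menezes \cite{JM18} made it quantitative for exclusion processes. Their argument uses product measures and bounded occupation numbers. In place of the product structure we use the Poisson equation of a birth-and-death process, as in Stein's method \cite{SS14}. To deal with crowded regions we average over a partition which depends on the configuration and is refined around these regions. No spectral gap for \eqref{sde} is needed. The decomposition \eqref{informal} plays the role of Varadhan's theorem on closed forms \cite{Va93}. The estimate of additive functionals by forward and backward martingales is taken from \cite{KV86, LZ88}, and the passage from colours to trajectories follows \cite{Re94}.

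The main results are the following.
\begin{itemize}
\item Starting from local equilibrium, the entropy relative to the local Gibbs state stays below $L^{d-2+o(1)}$, see Theorem \ref{thment}. Hence \eqref{hydro} holds with error $L^{-1+o(1)}$, see Corollary \ref{corlln}.
\item The decomposition \eqref{informal} holds, and $S$ is continuous and positive definite, see Theorem \ref{thmhodge} and Corollary \ref{corS}.
\item The empirical measure of the trajectories converges to the law of the diffusion generated by \eqref{gen}. Randomly chosen particles converge to independent copies of this diffusion, see Theorem \ref{thmmain}.
\end{itemize}
These results hold in every dimension $d\ge2$ and on every finite macroscopic time interval. The profile need not be close to a constant. Any smooth positive profile is admissible if the temperature is high enough. In contrast to \cite{FG11}, we do not treat singular or attractive potentials.

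\section{Configuration spaces and Gibbs measures}

\subsection{Conditions on the interaction}

We assume throughout:
\begin{description}
\item[(R)] (\emph{Regularity and repulsion}) $\phi\in C_0^\infty(\R^d)$ is even, $\phi\ge0$ and $\phi(0)>0$.
\end{description}
By a choice of the length unit, $\phi$ is supported in the unit ball. As for every non-negative function with bounded second derivatives, $|\nabla\phi|^2\le C\phi$. We put
\[
\mathfrak c=1-e^{-\phi},\qquad C_\phi=\int\mathfrak c\,dx,\qquad z_*=\frac1{eC_\phi}.
\]
Constants $c,C>0$ may depend on $\phi$, on the profile, on the time horizon $T$ and on fixed test functions. They never depend on $L$, which is always large. We fix a smooth $\vartheta:\R\to[0,1]$ with $\vartheta=1$ on $(-\infty,1]$ and $\vartheta=0$ on $[2,\infty)$.

\subsection{Gibbs measures and the Mayer series}

A configuration $\gamma$ is a locally finite subset of $\T_L$ or of $\R^d$. We write $\gamma\cup x$ and $\gamma\setminus x$ for adding and removing a point, $\gamma-a$ for a translate, and
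\[
\langle h,\gamma\rangle=\sum_{x\in\gamma}h(x),\qquad W(x,\gamma)=\sum_{y\in\gamma}\phi(x-y).
\]
Let $\zeta$ be a measurable function with $0\le\zeta\le\bar z<z_*$, and put $\omega(x,\gamma)=\zeta(x)e^{-W(x,\gamma)}$. A probability measure $\nu$ is a \emph{Gibbs measure with activity} $\zeta$ if, for all $h\ge0$,
\begin{equation}\label{gnz}
\nu\Big(\sum_{x\in\gamma}h(x,\gamma\setminus x)\Big)=\nu\Big(\int h(x,\gamma)\,\omega(x,\gamma)\,dx\Big).
\end{equation}
We use the following classical facts; see \cite[Chap.~4]{Ru69}, \cite{Ja19}, \cite{GK97} and \cite{Gi67}.
\begin{description}
\item[(G1)] There is exactly one such $\nu$. It is stochastically dominated by the Poisson measure of intensity $\bar z$, and its $k$-th correlation function is at most $\bar z^k$.
\item[(G2)] Its $k$-th truncated correlation function is
\[
\sum_{n\ge k}\frac1{(n-k)!}\int\varphi_n(x_1,\dots,x_n)\prod_{i=1}^n\zeta(x_i)\,dx_{k+1}\cdots dx_n .
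\]
The Ursell function $\varphi_n$ is translation invariant and vanishes unless all points lie within distance $n$ of $x_1$. Moreover $\int|\varphi_n|\,dx_2\cdots dx_n\le n^{n-2}C_\phi^{n-1}$.
\item[(G3)] For a constant activity $z\in(0,z_*)$ on $\R^d$, the Gibbs measure $\mu_z$ is translation invariant and ergodic. Its density $\varrho(z)$ is analytic, and $\varrho'>0$.
\end{description}
The series in (G2) converges geometrically. Taking $k=1,2$ gives
\begin{equation}\label{var}
\Var_\nu\langle h,\cdot\rangle\le C\int h^2\zeta\,dx .
\end{equation}

\subsection{The dynamics and local equilibrium}

Let $\T=\T_1$. Our condition on the initial profile is:
\begin{description}
\item[(M)] (\emph{Mayer regime}) $\rho_0=\varrho(z_0)$, where $z_0\in C^\infty(\T)$ and $0<z_0<z_*$.
\end{description}
Then \eqref{hydro}, with $\rho=\varrho(z)$ and $\lambda=\log z$, has a unique smooth solution on $[0,T]\times\T$, and $\min z_0\le z\le\bar z:=\max z_0$; see \cite{LSU68}. The \emph{local Gibbs state} $\nu_t$ is the Gibbs measure on $\T_L$ with activity $z(t,x/L)$. Its density with respect to $\sum_N\frac1{N!}dx_1\cdots dx_N$ is $\psi_te^{-E}$, where
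\[
\psi_t(\gamma)=Z_t^{-1}\exp\sum_{x\in\gamma}\lambda(t,x/L).
\]
Let $\rho_L(t,y)$ be the first correlation function of $\nu_t$ at the point $Ly$. Differentiating the series in (G2) term by term, we find
\begin{equation}\label{rhoL}
\|\rho_L-\rho\|_{C^1([0,T]\times\T)}\le C/L .
\end{equation}
By (G2), the correlation functions of $\nu_t$ around $Ly$ also converge in $L^1_{\rm loc}$ to those of $\mu_{z(t,y)}$, and the latter depend continuously on $z$. Suppose that $F$ depends only on the $n$ points in a bounded set and that $|F|\le Ce^{Cn}$. By inclusion and exclusion, $F(\gamma)=\sum_{\eta\subset\gamma}G(\eta)$, where $G$ lives on this set and $|G(\eta)|\le C^{|\eta|+1}$. Hence, by dominated convergence,
\begin{equation}\label{local}
\nu_t\big(F(\gamma-Ly)\big)\to\mu_{z(t,y)}(F)\ \text{boundedly},\qquad z\mapsto\mu_z(F)\ \text{is continuous}.
\end{equation}

From now on time is speeded up by $L^2$, so that the generator is $L^2\mathcal L$ and $X_i=x_i/L$. The number of particles may be random, and the labels are assigned uniformly at random. Let $f_t$ be the law of the configuration at time $t$, and put
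\[
g_t=\frac{df_t}{d\nu_t},\qquad H(t)=f_t(\log g_t),\qquad I(t)=f_t\Big(\sum_i|\nabla_i\log g_t|^2\Big).
\]
For $t>0$, and for each value of $N$, the function $g_t$ is either smooth and positive or identically zero. Our condition on the initial law is:
\begin{description}
\item[(LE)] (\emph{Local equilibrium}) $H(0)\le L^{d-1-\kappa}$ for some $\kappa\in(0,1)$.
\end{description}

\begin{remark}
(LE) holds for $f_0=\nu_0$. It also holds for $\nu_0$ conditioned on any event of probability at least $\exp(-L^{d-1-\kappa})$, for instance on the most likely number of particles.
\end{remark}

\subsection{Difference calculus on configuration spaces}

Let $\nu$ be a Gibbs measure on $\T_L$ with activity at most $\bar z$. Define
\[
D_xF(\gamma)=F(\gamma\cup x)-F(\gamma),\qquad \delta(u)=\sum_{x\in\gamma}u(x,\gamma\setminus x)-\int u(x,\gamma)\,\omega(x,\gamma)\,dx .
\]
By \eqref{gnz} these operations are adjoint to each other:
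\begin{equation}\label{adj}
\nu\big(G\,\delta(u)\big)=\nu\Big(\int u\,\omega\,D_xG\,dx\Big).
\end{equation}
The contraction estimate behind the next lemma is known, see \cite{Wu04, SS14}. We include the proof because we also need second differences.

\begin{lemma}\label{lemstein}
Let $|D_xF|\le a(x)$ for a bounded function $a$.
\begin{enumerate}
\item[(i)] If $F$ is bounded, then $F-\nu(F)=\delta(u)$ for some $u$ with $|u(x,\cdot)|\le\tilde a(x)$ and $\|\tilde a\|_p\le C\|a\|_p$ for $p=2,\infty$. If in addition $D_xD_yF=0$ for $|x-y|>R$, then $|D_yu(x,\cdot)|\le\|a\|_\infty k(x,y)$, where $k$ is symmetric and $\sup_y\int k(x,y)\,dx\le C_R$.
\item[(ii)] If $a\le1$, then $\log\nu(e^{F-\nu(F)})\le C\|a\|_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The operator $\cG F=-\delta(DF)$ generates the process with birth rate $\omega$ and death rate one. Let $\cG^y$ and $\cG^{y,y'}$ be the generators with birth rates $\omega(x,\gamma\cup y)$ and $\omega(x,\gamma\cup y\cup y')$. Direct computation gives
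\begin{align*}
D_y\cG F&=(\cG^y-1)D_yF+\int D_y\omega(x,\gamma)\,D_xF\,dx,\\
D_yD_{y'}\cG F&=(\cG^{y,y'}-2)D_yD_{y'}F+\int D_yD_{y'}\omega(x,\gamma)\,D_xF\,dx\\
&\quad+\int\big(D_{y'}\omega(x,\gamma\cup y)\,D_xD_yF+D_y\omega(x,\gamma\cup y')\,D_xD_{y'}F\big)\,dx .
\end{align*}
Here $|D_y\omega|\le\bar z\,\mathfrak c(x-y)$ and $|D_yD_{y'}\omega|\le\bar z\,\mathfrak c(x-y)\mathfrak c(x-y')$. Put $F_s=e^{s\cG}F$ and $\alpha=\bar zC_\phi<1$, and let
\[
a_s(y)=\|D_yF_s\|_\infty,\qquad b_s=\sup_y\int\|D_yD_{y'}F_s\|_\infty\,dy' .
\]
Markov semigroups contract the supremum norm. So Duhamel's formula yields
\begin{align*}
\|a_s\|_p&\le e^{-s}\|a\|_p+\alpha\int_0^se^{-(s-s')}\|a_{s'}\|_p\,ds',\\
b_s&\le e^{-2s}b_0+\int_0^se^{-2(s-s')}\big(2\alpha b_{s'}+C\|a_{s'}\|_\infty\big)\,ds' .
\end{align*}
Hence $\|a_s\|_p\le e^{-(1-\alpha)s}\|a\|_p$ and $\int_0^\infty b_s\,ds\le C(b_0+\|a\|_\infty)$. Thus $u=\int_0^\infty DF_s\,ds$ has the stated bounds. In the identity $F-F_s=\delta(\int_0^sDF_{s'}\,ds')$ we let $s\to\infty$. This shows that $F-\delta(u)$ is constant, and the constant is $\nu(F)$ by \eqref{adj}.

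(ii) By truncation we may assume that $F$ is bounded. For $0\le\tau\le1$, part (i) and \eqref{adj} give
\[
\Cov_\nu(F,e^{\tau F})\le C\tau\,\nu(e^{\tau F})\int\tilde a\,a\,dx .
\]
Divide by $\nu(e^{\tau F})$ and integrate over $\tau$.
\end{proof}

\section{An entropy estimate}\label{secent}

In this section we assume (R), (M) and $H(0)<\infty$. We mostly drop the index $t$, and all bounds are uniform in $t\le T$. We repeatedly use the entropy inequality $f(F)\le H+\log\nu(e^F)$.

An integration by parts, for each $N$ separately, gives Yau's formula
\begin{equation}\label{yau}
H'(t)=-L^2I(t)+f_t(\Xi),\qquad\Xi=\psi^{-1}(L^2\mathcal L\psi-\partial_t\psi),
\end{equation}
which is to be read in integrated form. We have $\nu(\Xi)=0$ and, with a constant $c_L(t)$,
\begin{equation}\label{Xi}
\Xi=c_L+\sum_{x\in\gamma}\big(\Delta\lambda+|\nabla\lambda|^2-\partial_t\lambda\big)\big(\tfrac xL\big)-\frac L2\sum_{x\ne y\in\gamma}\nabla\phi(x-y)\cdot\Big(\nabla\lambda\big(\tfrac xL\big)-\nabla\lambda\big(\tfrac yL\big)\Big).
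\end{equation}

We put
\[
K=(\log L)^{2/3}.
\]
What matters is that $e^{CK}=L^{o(1)}$, while $K^2\gg\log L\,\log\log L$. We divide $\T_L$ into dyadic cubes $Q$ of sides $2^{-k}L\ge1$. The smallest ones have side $\ell_0\in[1,2)$ and are called \emph{cells}. The number of particles in $Q$ is $n_Q$.

\begin{lemma}\label{lemcrowd}
For $\eps>0$ let $\cN_\eps=\sum_Bn_B^2\,1_{\{n_B>\eps K\}}$, where $B$ runs over the cells. Then $f(\cN_\eps)\le C(H+1)$, and $\nu(\cN_\eps^2)=O(L^{-k})$ for every $k$.
\end{lemma}

\begin{proof}
By (R), $n$ particles in one cell have energy at least $2cn^2-Cn$. Since $\phi\ge0$ and partition functions are at least one, $\nu(n_B=n\mid\gamma\setminus B)\le C^ne^{-2cn^2}$. This gives the second claim. By successive conditioning it also gives
\[
\nu(e^{c\cN_\eps})\le\big(1+Ce^{-c\eps^2K^2/2}\big)^{L^d}\le2 ,
\]
and the first claim follows from the entropy inequality.
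\end{proof}

For a cell $B$ let $B^+$ be the union of $B$ and its $3^d-1$ neighbours, and let $N_B$ be the number of particles in $B^+$. We call $B$ \emph{crowded} if $N_B>K$. Let $\cC=\cC(\gamma)$ be the set of crowded cells, and let $\cN=\sum_{B\in\cC}N_B^2$. Then
\begin{equation}\label{crowd}
K^2\,\#\cC\le\cN\le C\cN_{3^{-d}} .
\end{equation}

\begin{lemma}\label{lemrep}
There is a function $u$ with $|u|\le CK$ and $|\Xi-\delta(u)|\le C\cN+1$. It satisfies $|D_yu(x,\cdot)|\le Kk(x,y)$, where $k$ is symmetric and $\sup_y\int k\,dx\le C$. For all dyadic cubes $Q$,
\begin{equation}\label{mean}
\Big|\nu\Big(\int_Qu\,\omega\,dx\Big)\Big|\le\frac{C|Q|}L .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Xi_B$ collect the terms of \eqref{Xi} with $x\in B$. Each term is bounded, so $|\Xi_B|\le CN_B^2$ and $|D_y\Xi_B|\le C(N_B+1)$. Also, $\Xi_B$ depends only on $\gamma\cap B^+$. Therefore $F=\sum_B\vartheta(N_B/K)\,\Xi_B$ is bounded, $|D_yF|\le CK$, and $D_xD_yF=0$ for $|x-y|>C$. Let $u$ be given by Lemma \ref{lemstein}(i). Then
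\[
\Xi-\delta(u)=\mathcal R-\nu(\mathcal R),\qquad\text{where }\mathcal R=\Xi-c_L-F,\quad|\mathcal R|\le C\cN .
\]
It remains to prove \eqref{mean}. By \eqref{adj} and Lemma \ref{lemcrowd},
\[
\nu\Big(\int_Qu\omega\,dx\Big)=\nu\big(n_Q\delta(u)\big)=\nu(n_Q\Xi)+O(L^{-1}).
\]
For smooth $h$, the definition of $\Xi$ and an integration by parts give
\[
\nu\big(\langle h,\cdot\rangle\,\Xi\big)=\int h(x)\,\big(\Div(\rho_L\nabla\lambda)-\partial_t\rho_L\big)(t,x/L)\,dx .
\]
This extends to $h=1_Q$. The bracket is $O(1/L)$ by \eqref{hydro} and \eqref{rhoL}.
\end{proof}

For a dyadic cube $Q$ put $\Omega_Q=\int_Q\omega\,dx$ and $A_Q=K^{-1}\int_Qu\omega\,dx$. With $q(s)=s^2\wedge|s|$, we measure the deviation from local equilibrium in $Q$ by
\[
\Delta_Q=1+\frac{|Q|}{L^2}+|Q|\sum_{Y\in\{n,\Omega,A\}}q\Big(\frac{Y_Q-\nu(Y_Q)}{|Q|}\Big).
\]
Let $\ell$ be a dyadic side length and $\cC$ any set of cells. We denote by $\cP_\ell(\cC)$ the family of maximal dyadic cubes of side at most $\ell$ which contain no cell of $\cC$. These cubes partition the complement of $\bigcup\cC$. If one of them has side less than $\ell$, its parent contains a cell of $\cC$. Hence
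\begin{equation}\label{count}
\#\cP_\ell(\cC)\le(L/\ell)^d+C\,\#\cC\,\log L .
\end{equation}
We write $\cP_\ell$ for the random partition $\cP_\ell(\cC(\gamma))$.

\begin{lemma}\label{lemblocks}
$f\big(\sum_{Q\in\cP_\ell}\Delta_Q\big)\le C\big(H+L^{d-2}+(L/\ell)^d\log L\big)$.
\end{lemma}

\begin{proof}
Fix $Y\in\{n,\Omega,A\}$ and put $\bar Y_Q=Y_Q-\nu(Y_Q)$. Consider a deterministic family of disjoint cubes and numbers $\tau_Q$, and let $\tau=\sum\tau_Q1_Q$. For $Y=n$ we have $D_y\sum\tau_QY_Q=\tau(y)$. In the other two cases,
\[
\Big|D_y\sum_Q\tau_QY_Q\Big|\le C\int\big(k(x,y)+\mathfrak c(x-y)\big)|\tau(x)|\,dx .
\]
By Schur's test and Lemma \ref{lemstein}(ii) there are $c_0,C_0$ such that
\begin{equation}\label{expm}
\nu\Big(\exp\sum_Q\big(\tau_Q\bar Y_Q-C_0\tau_Q^2|Q|\big)\Big)\le1\qquad\text{if all }|\tau_Q|\le c_0 .
\end{equation}
Let $\mathcal T$ consist of $0$ and the numbers $\pm2^{-j}$ with $L^{-d}\le2^{-j}\le c_0$. Choosing $|\tau|$ comparable to a small multiple of $1\wedge(|\bar Y_Q|/|Q|)$, we see that
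\[
|Q|\,q(\bar Y_Q/|Q|)\le C+C\max_{\tau\in\mathcal T}\big(\tau\bar Y_Q-C_0\tau^2|Q|\big).
\]
Let $Z$ be the maximum, over all sets of cells $\cC$ and all $(\tau_Q)\in\mathcal T^{\cP_\ell(\cC)}$, of
\[
\sum_{Q\in\cP_\ell(\cC)}\big(\tau_Q\bar Y_Q-C_0\tau_Q^2|Q|\big)-\#\cP_\ell(\cC)\log\#\mathcal T-d\,\#\cC\log L .
\]
By \eqref{expm}, $\nu(e^Z)\le\sum_{\cC}L^{-d\#\cC}\le e$. Hence $f(Z)\le H+1$. We now insert $\cC=\cC(\gamma)$. By \eqref{count} and \eqref{crowd}, the two subtracted terms are together at most
\[
C\big((L/\ell)^d+\#\cC\log L\big)\log\log L\le C(L/\ell)^d\log L+C\cN .
\]
Lemma \ref{lemcrowd} completes the proof.
\end{proof}

\begin{theorem}\label{thment}
Suppose that (R) and (M) hold. Then
\[
\sup_{t\le T}H(t)+L^2\int_0^TI(t)\,dt\le e^{C(\log L)^{2/3}}\big(H(0)+L^{d-2}\big).
\]
\end{theorem}

\begin{proof}
By \eqref{yau} and Lemmas \ref{lemcrowd} and \ref{lemrep},
\begin{equation}\label{start}
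H'\le-L^2I+f(\delta(u))+C(H+1).
\end{equation}
Let $m_Q=KA_Q/\Omega_Q$ be the $\omega$-weighted average of $u$ over $Q$. Define $u_\ell(x,\gamma)=m_Q(\gamma)$ if $x\in Q\in\cP_\ell$, and $u_\ell=u$ on the crowded cells. We split $u=u_r+(u-u_r)$, where the dyadic side length $r$ will be chosen at the end.

\emph{Step 1: bounds on the averages.} We have $|m_Q|\le CK$. Removing any one particle changes $A_Q$ and $\Omega_Q$ by at most $C$. Therefore
\[
|m_Q(\gamma\setminus x)-m_Q(\gamma)|\le CK\big(1\wedge\Omega_Q(\gamma)^{-1}\big),\qquad x\in\gamma .
\]
By \eqref{gnz} and \eqref{rhoL}, $\nu(\Omega_Q)=\nu(n_Q)\ge c|Q|$. So, with a smaller $c$, either $\Omega_Q\ge c|Q|$ or $\Delta_Q\ge c|Q|$. In both cases $|Q|m_Q^2\le CK^2\Delta_Q$; in the first case this follows from \eqref{mean} and $|A_Q|\le C|Q|$. Furthermore $n_Q\le C(|Q|+\Delta_Q)$, and $|ab|\le C(a^2+q(b))$ for bounded $a$. Distinguishing the same two cases, we obtain for all $x\in\gamma$
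\begin{align}
|m_Q\,(n_Q-\Omega_Q)|+n_Q\,|m_Q(\gamma\setminus x)-m_Q(\gamma)|&\le CK\Delta_Q,\label{m1}\\
|Q|\,m_Q(\gamma\setminus x)^2&\le CK^2\Delta_Q .\label{m2}
\end{align}
Call $x\in\gamma$ \emph{regular} if it lies in no $B^+$ with $B\in\cC(\gamma)$. Removing a regular particle changes neither $\cC$ nor the partitions. At most $\cN$ particles are not regular.

\emph{Step 2: the averaged part.} By the last two statements,
\[
\delta(u_r)=\sum_{Q\in\cP_r}\Big(m_Q(n_Q-\Omega_Q)+\sum_{x\in\gamma\cap Q\text{ regular}}\big(m_Q(\gamma\setminus x)-m_Q(\gamma)\big)\Big)+O(K\cN).
\]
Thus \eqref{m1} and Lemmas \ref{lemcrowd} and \ref{lemblocks} give
\begin{equation}\label{part1}
f(\delta(u_r))\le CK\big(H+L^{d-2}+(L/r)^d\log L\big).
\end{equation}

\emph{Step 3: the oscillating part.} By \eqref{adj},
\[
f(\delta(u-u_r))=\nu\Big(\int(u-u_r)\,\omega\,\big(g(\gamma\cup x)-g(\gamma)\big)\,dx\Big).
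\]
We write $u-u_r=(u-u_{\ell_0})+\sum_{\ell<r}(u_\ell-u_{2\ell})$. The function $(u-u_{\ell_0})\omega$ vanishes on the crowded cells, and it has integral zero over each other cell. The function $(u_\ell-u_{2\ell})\omega$ lives on the cubes $Q\in\cP_{2\ell}$ of side exactly $2\ell$. On such a cube it has integral zero and is bounded by $C\max_{Q'}|m_{Q'}|$, where $Q'\in\cP_\ell$ runs over the children of $Q$.

For fixed $\gamma$ we apply the $L^1$ Poincar\'e inequality to $x\mapsto g(\gamma\cup x)$ on each of these cubes. This gives
\[
f(\delta(u-u_r))\le C\,\nu\Big(\int\Lambda(x,\gamma)\,|\nabla_xg(\gamma\cup x)|\,dx\Big).
\]
Here $\Lambda=0$ on the crowded cells. Elsewhere $\Lambda=K+\sum_\ell\ell\max_{Q'}|m_{Q'}|$, where the sum runs over those $\ell<r$ for which $x$ lies in a cube $Q$ as above.

Outside the crowded cells we have $\omega\ge e^{-CK}$. We may therefore insert the factor $e^{CK}\omega$ and apply \eqref{gnz}. By Young's inequality,
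\[
f(\delta(u-u_r))\le\frac12L^2I+\frac{e^{CK}}{L^2}\,f\Big(\sum_{x\in\gamma}\Lambda(x,\gamma\setminus x)^2\Big).
\]
For particles which are not regular we use $\Lambda\le CKr$. For the others we use \eqref{m2}, together with the bound $n_Q\le K|Q|$ for cubes without crowded cells. There are at most $C\log L$ scales, so
\[
\sum_{x\in\gamma}\Lambda(x,\gamma\setminus x)^2\le CK^3\log L\,\Big(r^2\cN+L^d+\sum_{\ell<r}\ell^2\sum_{Q'\in\cP_\ell}\Delta_{Q'}\Big).
\]
Since $d\ge2$, we have $\ell^2(L/\ell)^d\le L^d$. So Lemmas \ref{lemcrowd} and \ref{lemblocks} yield
\begin{equation}\label{part2}
f(\delta(u-u_r))\le\frac12L^2I+e^{C_1K}\Big(L^{d-2}+\frac{r^2}{L^2}H\Big),
\end{equation}
where $C_1$ does not depend on $r$.

We choose $r$ with $e^{C_1K}\le L/r<2e^{C_1K}$. Then \eqref{start}, \eqref{part1} and \eqref{part2} give
\[
H'\le-\tfrac12L^2I+CKH+e^{CK}L^{d-2},
\]
and Gronwall's lemma proves the theorem.
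\end{proof}

\begin{corollary}\label{corlln}
Suppose that (R), (M) and (LE) hold. Then for measurable $h$ with $|h|\le1$ and for $t\le T$,
\[
\EE\Big|L^{-d}\sum_ih(X_i(t))-\int_\T h\,\rho(t,\cdot)\,dy\Big|\le e^{CK}\Big(\frac1L+\sqrt{H(0)/L^d}\Big).
\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{lemstein}(ii) to $\pm\tau\langle h(\cdot/L),\gamma\rangle$ with $\tau^2=(H(t)+1)L^{-d}$. Then use the entropy inequality, Theorem \ref{thment} and \eqref{rhoL}.
\end{proof}

\section{The tagged particle process}

\subsection{The environment seen from the tagged particle}

In this subsection $z\in(0,z_*)$ is fixed and $\mu=\mu_z$. We consider functions and vector fields of $(x,\gamma)$, where $x\in\R^d$ is the tagged particle and $\gamma$ is the configuration of the others. A vector field $J$ has a component $J_0\in\R^d$ for the tagged particle and a component $J_y\in\R^d$ for each $y\in\gamma$. We put $|J|^2=|J_0|^2+\sum_y|J_y|^2$. The gradient $\nabla$ is taken in all particles. A vector $e\in\R^d$ is identified with the field $J_0=e$, $J_y=0$. We write $\partial_e$ for the derivative in $x$ along $e$, and $W=W(x,\gamma)$.

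A function or field is \emph{invariant} if it is unchanged by joint translations of $x$ and $\gamma$. Invariant objects are integrated at $x=0$. We denote by $\langle\cdot,\cdot\rangle_z$ and $\|\cdot\|_z$ the scalar product and norm of invariant fields with respect to the Palm measure
\[
\mu^0=\frac z{\varrho(z)}\,e^{-W}\mu .
\]
This is the Gibbs measure with activity $ze^{-\phi}$. Up to the choice of test functions, $\|\nabla F\|_z^2$ is the Dirichlet form of the environment process of \cite{FG11}.

\begin{definition}
An invariant function or field is \emph{local} if it is smooth in the positions of the particles and if the following holds for some $R$. Particles at distance more than $R$ from $x$ have no influence on it, and the components of a field at such particles vanish. Each derivative, including that of order zero, is bounded by $Ce^{Cn}$, where $n$ is the number of particles within distance $R$ of $x$.

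The \emph{self-diffusion matrix} is the symmetric matrix given by the usual formula
\[
e\cdot S(z)e=\inf_{F\text{ local}}\|e+\nabla F\|_z^2 .
\]
\end{definition}

By (G1), local objects have all moments. For a local field let $\Div_EJ=\Div J-J\cdot\nabla E$, where $E$ is the formal energy of $\gamma\cup x$. Let $\Div'$ be defined in the same way with the energy of $\gamma$ alone. Then $e^{-W}\Div_EJ=\Div'(e^{-W}J)$, and
\begin{equation}\label{ibp}
\mu^0(\Div_EJ)=0 .
\end{equation}
Indeed, the contribution of the tagged particle vanishes by the translation invariance of $\mu$. That of the other particles vanishes by \eqref{gnz} and an integration by parts.

The \emph{curls} are the finite sums of the fields
\begin{equation}\label{curl}
\curl_eJ=(\Div_EJ)\,e-e^{W}\partial_e(e^{-W}J),\qquad e\in\R^d,\ J\text{ local}.
\end{equation}
Let $\mathcal V$ be the linear span of the curls and of the fields $e^Wb$, $b\in\R^d$. Partial derivatives commute, so $\Div_E$ vanishes on $\mathcal V$. By \eqref{ibp}, $\mathcal V$ is orthogonal to the gradients of local functions. Our aim is to show that the two spaces together span a dense subspace.

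Fix a smooth radial probability density $\theta$ with support in the open unit ball, and put $\theta_R=R^{-d}\theta(\cdot/R)$. The vector kernel
\[
k_R(a)=\frac{a}{|\mathbb S^{d-1}|\,|a|^d}\int_{|a'|>|a|}\theta_R(a')\,da'
\]
has compact support and satisfies $\|k_R\|_1\le CR$ and $\Div k_R=\delta_0-\theta_R$. Convolutions act on the variable $x$, with $\gamma$ fixed. They map local objects to local objects.

We say that $G$ has a \emph{weak gradient} if, for every $n$ and $\mu$-almost every $\gamma$, the function $(x,y_1,\dots,y_n)\mapsto G(x,\gamma\cup y_1\cup\dots\cup y_n)$ belongs to $W^{1,1}_{\rm loc}$. Its derivatives are then the components of a field $\nabla G$. The chain rule and the product rule hold for weak gradients.

\begin{lemma}\label{lemHW}
Let $G$ be bounded and invariant, with a weak gradient such that $\|\nabla G\|_z<\infty$. Then $\nabla G$ is a $\|\cdot\|_z$-limit of gradients of local functions.
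\end{lemma}

\begin{proof}
Let $\mathsf P$ be the probability measure proportional to $1_{\{|x|<1\}}e^{-W}dx\,\mu(d\gamma)$, with expectation $\mathsf E$. The map
\[
F\mapsto\bar F(x,\gamma)=\int\theta(x-a)F(x-a,\gamma-a)\,da
\]
produces invariant functions and leaves $G$ fixed. Moreover $\|\nabla\bar F\|_z^2\le C\,\mathsf E(F^2+|\nabla F|^2)$. So it suffices to approximate $G$ in $H^1(\mathsf P)$ by functions which have all properties of local functions except invariance.

Let $\chi:\R^d\to[0,1]$ be smooth, equal to one for $|y|\le1$, and positive exactly for $|y|<2$. Put $p(y)=\sin^2(\frac\pi2\chi(y/R))$, so that $|\nabla p|^2\le CR^{-2}p(1-p)$. Keep each $y\in\gamma$ independently with probability $p(y)$. Call the kept points $\eta$ and the others $\eta'$.

By \eqref{gnz}, iterated, the law of $\eta'$ given $(x,\eta)$ is $\mu$ weighted by
\[
\prod_{y\in\eta'}(1-p(y))\,e^{-W(y,\eta\cup x)}
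\]
and normalized. It is the Gibbs measure with activity $z(1-p)e^{-W(\cdot,\eta\cup x)}$. Let $\tilde G=\mathsf E(G\mid x,\eta)$. For $x_j\in\eta\cup x$ we get
\begin{equation}\label{covterm}
\nabla_j\tilde G=\mathsf E(\nabla_jG\mid x,\eta)-\Cov\Big(G,\sum_{y\in\eta'}\nabla\phi(x_j-y)\,\Big|\,x,\eta\Big).
\end{equation}
Let $a_j\in\R^d$ with $\sum|a_j|^2=1$. By \eqref{var} and $|\nabla\phi|^2\le C\phi$, the conditional variance of $\sum_{y\in\eta'}\sum_ja_j\cdot\nabla\phi(x_j-y)$ is at most
\[
C\int\sum_j|a_j|^21_{\{|x_j-y|\le1\}}\,W(y,\eta\cup x)\,e^{-W(y,\eta\cup x)}\,dy\le C .
\]
Hence the squares of the covariances in \eqref{covterm} sum to at most $C\Var(G\mid x,\eta)$. The pair $(x,\eta)$ determines $\gamma$ in the ball of radius $R$. It follows that $\tilde G\to G$ and $\nabla\tilde G\to\nabla G$ in mean square as $R\to\infty$, where $\nabla\tilde G$ is extended by zero to $\eta'$.

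Now put
\[
F(x,\gamma)=\mathsf E(\tilde G\mid x,\gamma)=\sum_{\eta\subset\gamma}\tilde G(x,\eta)\prod_{y\in\eta}p(y)\prod_{y\in\gamma\setminus\eta}(1-p(y)).
\]
Then $\nabla F-\mathsf E(\nabla\tilde G\mid x,\gamma)$ has tagged component zero. Its component at $y$ is $\mathsf E(\tilde G\,\xi_y\mid x,\gamma)$, where
\[
\xi_y=\frac{1_{\{y\in\eta\}}-p(y)}{p(y)(1-p(y))}\,\nabla p(y),
\]
and $\xi_y=0$ if $p(y)\in\{0,1\}$. Given $(x,\gamma)$, the $\xi_y$ are independent and centred, with variances at most $CR^{-2}$. By Bessel's inequality the squared norm of the difference is at most $CR^{-2}\,\mathsf E(\tilde G^2\mid x,\gamma)$. Thus $F\to G$ in $H^1(\mathsf P)$. The same bound shows that the linear map $\tilde G\mapsto F$ is continuous in the $H^1$ norms.

It remains to regularize $\tilde G$ for fixed $R$. We first set it to zero for large $|\eta|$. For $|\eta|=n$, the law of $(x,\eta)$ has a density comparable to $\prod_ip(y_i)$. Since $\tilde G$ is bounded and $p$ vanishes to infinite order on $\{|y|=2R\}$, we can cut off $\tilde G$ near this sphere at an arbitrarily small cost in $H^1$. Then we mollify. The corresponding $F$ is smooth and depends only on the particles in a ball. Its derivatives grow polynomially in their number.
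\end{proof}

\begin{theorem}\label{thmhodge}
The closure of $\mathcal V$ is the orthogonal complement, with respect to $\langle\cdot,\cdot\rangle_z$, of the gradients of local functions.
\end{theorem}

\begin{proof}
Let $w$ be an invariant field with $\|w\|_z<\infty$ which is orthogonal to both spaces. We show that $w=0$. By H\"older's inequality, $|w|\in L^{3/2}(\mu)$. Orthogonality to the fields $e^Wb$ means that $\mu(w_0)=0$. Orthogonality to $\curl_e(e^WJ)$ means that
\[
\mu\big((e\cdot w_0)\Div'J\big)=\mu(w\cdot\partial_eJ)\qquad\text{for all local }J .
\]
We apply this with the $\alpha$-th unit vector and the field $k_R^\alpha(-\,\cdot\,)*J$, and sum over $\alpha$. With $F_R=\sum_\alpha k_R^\alpha*w_0^\alpha$, the translation invariance of $\mu$ gives
\begin{equation}\label{weak}
\mu(F_R\Div'J)=-\mu\big((w-\theta_R*w)\cdot J\big).
\end{equation}

This means that $F_R$ has the weak gradient $w-\theta_R*w$. Indeed, take for $J$ the integral over all translates of a field which has compact support in $x$ and is not invariant. We then obtain \eqref{weak} for the latter field, with $dx\otimes\mu$ in place of $\mu$. Now take fields of the form
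\[
J_0=a(x)F(\gamma)\qquad\text{or}\qquad J_y=a(x,y)F(\gamma\setminus y)e^{W(y,\gamma\setminus y)},
\]
with $a\in C_0^\infty$ and $F$ a smooth cylinder function. By \eqref{gnz}, this identifies the distributional derivatives in $x$ and in one added point. Adding further points at Lebesgue distributed positions preserves null sets, again by \eqref{gnz}. So the same holds for $n$ added points.

The field $\theta_R*w$ need not be square integrable, so we truncate. Let $M$ exceed the mean of $e^W$ under the Poisson measure of intensity $z$. Put
\[
\Theta_R=\vartheta\big(M^{-1}\theta_R*e^W\big),\qquad G_R=\Theta_R\,R^2\arctan(F_R/R^2).
\]
Then
\begin{equation}\label{gradG}
\nabla G_R=\frac{\Theta_R}{1+R^{-4}F_R^2}\,(w-\theta_R*w)+R^2\arctan(F_R/R^2)\,\nabla\Theta_R .
\end{equation}
The variable $\theta_R*e^W$ is increasing in $\gamma$. Under the Poisson measure it is an average of a field with finite range of dependence and with all moments. So (G1) gives $\mu(\theta_R*e^W\ge M)=O(R^{-k})$ for every $k$. The field $\nabla\Theta_R$ vanishes outside this event and is bounded in $L^4(\mu)$. Hence the last term of \eqref{gradG} tends to zero in $\|\cdot\|_z$. Since $\mu(|F_R|)\le CR$, the fraction in \eqref{gradG} tends to one in probability.

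Next, $\mu(|\theta_R*w|)\to0$. For the tagged component this is the ergodic theorem. For the other components we may assume, by approximation in $L^1$, that they are bounded and vanish for large $|y-x|$. Then $\sum_y|\theta_R*w_y|^2$ has mean $O(R^{-d})$.

Finally, by the Cauchy--Schwarz inequality,
\[
\Theta_R^2\,|\theta_R*w|^2\le2M\,\theta_R*\big(e^{-W}|w|^2\big),
\]
and the right-hand side is uniformly integrable in $R$. Altogether $\|\nabla G_R-w\|_z\to0$. By Lemma \ref{lemHW}, $\langle w,\nabla G_R\rangle_z=0$. Hence $w=0$.
\end{proof}

\begin{corollary}\label{corS}
$S$ is continuous and positive definite on $(0,z_*)$. For all $z\in(0,z_*)$, $e\in\R^d$ and $\eps>0$ there are a local function $F$ and a curl $V$ such that, for all $z'$ near $z$,
\[
\Big\|e+\nabla F-V-\frac{\varrho(z')}{z'}\,e^WS(z')e\Big\|_{z'}<\eps .
\]
\end{corollary}

\begin{proof}
By Theorem \ref{thmhodge},
\[
e\cdot S(z)e=\sup_{J\in\mathcal V}\big(2\langle e,J\rangle_z-\|J\|_z^2\big).
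\]
In view of \eqref{local}, this quantity is both an infimum and a supremum of continuous functions of $z$. So it is continuous. Taking for $J$ a small positive multiple of $e^We$ shows that it is positive for $e\ne0$.

Let $j$ be the projection of $e$ onto the closure of $\mathcal V$. By Theorem \ref{thmhodge} it is a limit of fields $e+\nabla F$, and $\mu^0(j_0)=S(z)e$ by polarization. It is also a limit of fields $V+e^Wb$ with curls $V$. By \eqref{curl}, \eqref{ibp} and translation invariance, $\mu^0(V_0)=0$. Since $\mu^0(e^W)=z/\varrho(z)$, the vectors $b$ converge to $\varrho(z)z^{-1}S(z)e$. This proves the inequality for $z'=z$, and by continuity it holds near $z$.
\end{proof}

\subsection{Additive functionals out of equilibrium}

We return to the torus and assume (R), (M) and (LE). For quantities $Y^i$ attached to the particles we write
\[
\EE^*Y=L^{-d}\,\EE\sum_iY^i .
\]
By Corollary \ref{corlln}, $\EE^*1\le C$. A local function or field is attached to particle $i$ by tagging this particle.

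Let $\sigma$ be the periodization of $\exp(-\sqrt{1+|x|^2})$ on $\T_L$; note that $|\nabla\sigma|\le\sigma$. We use the cutoff
\[
\Theta^i=\vartheta(n_i/K),\qquad n_i=\sum_{j\ne i}\sigma(x_i-x_j).
\]
On the support of $\Theta^i$, a given derivative of a local function is bounded by $e^{CK}$. Each cell contains at most $CK$ particles with $n_i\le2K$.

A family of smooth, time dependent vector fields $J^i$ on $\T_L^N$ is called \emph{tame} if
\[
|J^i_j|\le e^{CK}\big(1_{\{i=j\}}+\sigma(x_i-x_j)1_{\{n_i\le2K\}}\big).
\]
For a tame family we have, with a larger $C$,
\begin{equation}\label{schur}
\sum_j|J^i_j|\le e^{CK},\qquad\sum_i|J^i_j|\le e^{CK}.
\end{equation}

\begin{lemma}\label{lemloceq}
\begin{enumerate}
\item[(i)] Uniformly in $t\le T$ we have $\EE^*1_{\{n_i\ge K\}}\le L^{-1-\kappa+o(1)}$.
\item[(ii)] Let $F(t,y;\cdot)$, $t\le T$, $y\in\T$, be measurable invariant functions which depend only on the $n$ particles within distance $R$ of the tagged one. Suppose that $|F|\le Ce^{Cn}$. Then
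\[
\EE^*\int_0^T\Theta^iF(t,X_i;\cdot)\,dt\to\int_0^T\!\!\int_\T\rho(t,y)\,\mu^0_{z(t,y)}\big(F(t,y;\cdot)\big)\,dy\,dt .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $\bar n_B=n_B1_{\{n_B>\eps K\}}$. If $\eps$ is small, then $n_i\ge K$ implies $\sum_B\bar n_Be^{-\dist(x_i,B)}\ge1$. Since $\bar n_Bn_{B'}\le\bar n_B^2+\bar n_{B'}^2$, the number of such particles is at most
\[
\sum_{B,B'}\bar n_Bn_{B'}e^{-\dist(B,B')}\le C\cN_\eps .
\]
Now use Lemma \ref{lemcrowd} and Theorem \ref{thment}.

(ii) The function $V=\sum_i\Theta^iF(t,X_i;\cdot)$ satisfies $|D_xV|\le e^{CK}$. We apply Lemma \ref{lemstein}(ii) and the entropy inequality to $\pm e^{-CK}L^{-1/2}V$. This gives
\[
|f_t(V)-\nu_t(V)|\le e^{CK}\big(L^{1/2}H(t)+CL^{d-1/2}\big)=o(L^d).
\]
The limit of $L^{-d}\nu_t(V)$ is computed from \eqref{gnz} and \eqref{local}. The cutoff disappears in the limit by (G1).
\end{proof}

We write $O_*$ for terms bounded by $e^{CK}(L^{-1}+1_{\{n_i\ge K\}})$. By Lemma \ref{lemloceq}(i), they tend to zero in $L^2(\EE^*\otimes dt)$. For a vector field on $\T_L^N$ let
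\[
\Div_\nu J=(\psi e^{-E})^{-1}\Div(\psi e^{-E}J)=\Div_EJ+L^{-1}\sum_jJ_j\cdot\nabla\lambda(t,X_j).
\]
From now on $0\le t_0<t_1\le T$. Time integrals run over $[t_0,t_1]$ and are taken along the process.

\begin{lemma}\label{lemKV}
For every tame family $J$,
\[
\EE^*\Big|\int L\Div_\nu J\,dt\Big|\le C\Big(\EE^*\int|J|^2\,dt\Big)^{1/2}+o(1),
\]
where $C$ does not depend on $J$. Furthermore, the measures $\EE^*1_{\{X_i\in\,\cdot\,\}}$ on $C([0,T],\T)$ are tight as $L\to\infty$.
\end{lemma}

\begin{proof}
Condition on $N$, and suppose first that $t_0>0$. Let $\Div_fJ=\Div_\nu J+J\cdot\nabla\log g$. This is the divergence with respect to the smooth positive density of $f_t$. On the compact manifold $\T_L^N$ we solve
\[
L\Div_f\nabla h_t=\Div_fJ^i_t .
\]
The solution with mean zero is smooth in space and time, and $L^2\EE|\nabla h_t|^2\le\EE|J^i_t|^2$.

The time reversed process is a diffusion with generator $L^2(\mathcal L+2\nabla\log(g\psi)\cdot\nabla)$, see \cite{HP86}. We add It\^o's formulas for $h$ in the two directions of time. The boundary terms and the terms $\partial_th$ cancel, and we get
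\[
2\int L\Div_fJ^i\,dt=-M-\hat M .
\]
Here $M$ and $\hat M$ are increments of a forward and of a backward martingale. Each has second moment at most $2\,\EE\int|J^i|^2dt$. We sum over $i$ and average over $N$. By \eqref{schur} and Theorem \ref{thment},
\begin{equation}\label{fisher}
\EE^*\int_0^T|L\,J\cdot\nabla\log g|\,dt\le e^{CK}\Big(L^{2-d}\int_0^TI\,dt\Big)^{1/2}\to0 .
\end{equation}
This proves the first claim. The case $t_0=0$ follows by letting $t_0\downarrow0$.

Subtracting the backward equation for $x_i$ from the forward equation gives
\[
X_i(t_1)-X_i(t_0)=\tfrac1{\sqrt2}\big(\beta_i-\hat\beta_i\big)-\int\big(\nabla\lambda(t,X_i)+L\nabla_i\log g\big)\,dt .
\]
Here $\beta_i$ and $\hat\beta_i$ are the increments over $[t_0,t_1]$ of a forward and of a backward Brownian motion. Together with \eqref{fisher}, this gives tightness.
\end{proof}

\begin{lemma}\label{lemerg}
For smooth $\varphi$ on $[0,T]\times\T$, with $\varphi,\rho,z$ evaluated at $(t,X_i)$,
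\[
\EE^*\Big|\int\varphi\,\Big(\Theta^i\,\frac\rho z\,e^W-1\Big)\,dt\Big|\to0 .
\]
\end{lemma}

\begin{proof}
Let $J_R$ be the local field whose only non-zero component is the tagged one, $e^W(k_R*e^{-W})$. Then $\Div_EJ_R=1-e^W\theta_R*e^{-W}$. So the integrand equals
\[
-\Div_\nu(\varphi\,\Theta^iJ_R)+\varphi\,\Theta^ie^W\Big(\frac\rho z-\theta_R*e^{-W}\Big)+O_* .
\]
By Lemma \ref{lemKV}, the first term contributes $O(e^{CK}/L)$. By Lemma \ref{lemloceq}(ii), the second contributes in the limit at most
\[
C\iint\mu_{z}\big(|\varrho(z)/z-\theta_R*e^{-W}|\big)\,dy\,dt,\qquad z=z(t,y).
\]
Since $\mu_z(e^{-W})=\varrho(z)/z$, this tends to zero as $R\to\infty$ by the ergodic theorem.
\end{proof}

\subsection{The scaling limit}

We know only that $S$ is continuous. In the next statement, a smooth field $b$ therefore stands in for $S\nabla G$.

\begin{proposition}\label{propmart}
Let $G$ be a smooth function and $b$ a smooth vector field on $[t_0,t_1]\times\T$, and let $\eps>0$. There is a tame family $U$ such that, with $M^i=\sqrt2\int\sum_jU^i_j\cdot dB_j$,
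\begin{multline*}
\limsup_{L\to\infty}\EE^*\Big|\big[G(t,X_i(t))\big]_{t_0}^{t_1}-\int\Big(\partial_tG+\frac{\Div(\rho b)}\rho-\nabla\lambda\cdot\nabla G\Big)(t,X_i)\,dt-M^i\Big|\\
\le C\big(\eps+\|b-S(z)\nabla G\|_{L^2([t_0,t_1]\times\T)}\big).
\end{multline*}
The constant $C$ does not depend on $G$, $b$ or $\eps$.
\end{proposition}

\begin{proof}
We apply Corollary \ref{corS} to the unit vectors $e_\alpha$ and use a smooth partition of unity on the compact range of $z$. This gives a function $\chi(t,y;\cdot)$ and fields $Z_\alpha(t,y;\cdot)$ such that
\begin{equation}\label{approx}
\Big\|\nabla G+\nabla\chi-\sum_\alpha\curl_{e_\alpha}Z_\alpha-\frac\rho z\,e^WS(z)\nabla G\Big\|_{z(t,y)}\le\eps\qquad\text{for all }(t,y).
\end{equation}
They are finite linear combinations of local functions and fields, with smooth coefficients depending on $(t,y)$. In \eqref{approx}, $(t,y)$ is a parameter and $\nabla G=\nabla G(t,y)\in\R^d$.

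On the torus we tag particle $i$ and set $y=X_i$. With $v=\psi e^{-E}$, define
\[
\curl^\nu_eJ=(\Div_\nu J)\,e-v^{-1}\partial_e(vJ).
\]
Then $\Div_\nu\curl^\nu_eJ=0$ exactly. Put
\[
\Phi^i=G+L^{-1}\Theta^i\chi,\qquad U^i=L\nabla\Phi^i,\qquad J^i=U^i-\sum_\alpha\curl^\nu_{e_\alpha}(\Theta^iZ_\alpha)-\Theta^i\,\frac\rho z\,e^Wb .
\]
The families $U$ and $J$ are tame. Up to $O_*$, the field $J^i$ equals $\Theta^i$ times the field in \eqref{approx}, with $b$ in place of $S\nabla G$. So Lemma \ref{lemloceq} gives
\begin{equation}\label{small}
\limsup_{L\to\infty}\EE^*\int|J|^2\,dt\le C\big(\eps^2+\|b-S\nabla G\|_{L^2}^2\big).
\end{equation}

By It\^o's formula,
\[
[\Phi^i]_{t_0}^{t_1}=\int\big(\partial_t\Phi^i+L\Div_EU^i\big)\,dt+M^i .
\]
Here $\Phi^i$ and $\partial_t\Phi^i$ differ from $G$ and $\partial_tG$ by at most $e^{CK}/L$. The cutoff and the local functions are invariant, so $\sum_jU^i_j=\nabla G+O_*$. On $\{n_i<K\}$ the field $U^i$ has finite range. Therefore
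\[
L\Div_EU^i=L\Div_\nu U^i-\nabla\lambda\cdot\nabla G+O_* .
\]
As a function of $x_i$, the weight $v$ is proportional to $z(t,X_i)e^{-W}$. Hence
\begin{equation}\label{final}
L\Div_\nu U^i=L\Div_\nu J^i+\Theta^i\,\frac{e^W}z\Div(\rho b)+L\,\frac\rho z\,e^W\,b\cdot\nabla_i\Theta^i .
\end{equation}
The time integral of the first term is estimated by Lemma \ref{lemKV} and \eqref{small}. By Lemma \ref{lemerg}, the second term can be replaced by $\rho^{-1}\Div(\rho b)$. The third term is bounded by $Le^{CK}1_{\{n_i\ge K\}}$. By Lemma \ref{lemloceq}(i), it contributes at most $L^{-\kappa+o(1)}$.
\end{proof}

\begin{remark}
The last term of \eqref{final} is the error described in the introduction. It is here that the entropy has to be of smaller order than a surface.
\end{remark}

By Corollary \ref{corS}, the operator \eqref{gen} is uniformly elliptic and in divergence form, with a bounded drift. We recall the following from \cite{Ar68, LSU68}. For $h\in C(\T)$, the equation $\partial_tG+\mathcal A_tG=0$ with $G(t_1)=h$ has a unique weak solution $G(t)=P_{t,t_1}h$. It is H\"older continuous for $t<t_1$, with bounds that depend only on $\|h\|_\infty$, on $t_1-t$ and on the bounds for the coefficients. The operators $P_{t_0,t_1}$ are the transition operators of a Markov process with continuous paths. We denote its law on $C([0,T],\T)$, for the starting point $y$ at time zero, by $\mathbf P_y$. This law depends continuously on $y$. We put
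\[
\mathbf P=\int\mathbf P_y\,\rho_0(y)\,dy\Big/\int\rho_0\,dy .
\]

\begin{theorem}\label{thmmain}
Let $d\ge2$, and suppose that (R), (M) and (LE) hold. Let $\Psi$ be a bounded continuous function on $C([0,T],\T)$. For each $L$, let $Y^i$ be arbitrary measurable functions of the initial positions with $|Y^i|\le1$. Then
\begin{equation}\label{main}
\lim_{L\to\infty}\EE\Big|L^{-d}\sum_iY^i\big(\Psi(X_i)-\mathbf P_{X_i(0)}(\Psi)\big)\Big|=0 .
\end{equation}
In particular:
\begin{enumerate}
\item[(i)] The empirical measure $N^{-1}\sum_i\delta_{X_i}$ of the trajectories converges to $\mathbf P$ in probability.
\item[(ii)] For every $k$, the joint law of the trajectories of $k$ particles, chosen uniformly at random, converges to $\mathbf P^{\otimes k}$.
\item[(iii)] For a particle chosen uniformly at random, the conditional expectation of $\Psi(X_i)$, given all initial positions, differs from $\mathbf P_{X_i(0)}(\Psi)$ by an amount which tends to zero in probability.
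\end{enumerate}
\end{theorem}

\begin{proof}
We first allow the weights $Y^i$ to depend on the whole process up to time $t_0$. We claim that for $h\in C(\T)$,
\begin{equation}\label{step}
\EE\Big|L^{-d}\sum_iY^i\big(h(X_i(t_1))-P_{t_0,t_1}h(X_i(t_0))\big)\Big|\to0 .
\end{equation}
By the maximum principle we may assume that $h$ is smooth. Let $S_\eps$ be a smooth symmetric matrix field on $[0,T]\times\T$ with $|S_\eps-S(z)|\le\eps$. Let $G_\eps$ be the smooth solution of the backward equation with $S_\eps$ in place of $S$ and with $G_\eps(t_1)=h$. The energy estimate gives $\|\nabla G_\eps\|_{L^2}\le C$, and it shows that $G_\eps(t_0)\to P_{t_0,t_1}h$ in $L^2(\T)$ as $\eps\to0$. By the H\"older bound this convergence is uniform.

We apply Proposition \ref{propmart} with $G=G_\eps$ and $b=S_\eps\nabla G_\eps$. The time integral vanishes, so
\[
\limsup_{L\to\infty}\EE^*\big|h(X_i(t_1))-G_\eps(t_0,X_i(t_0))-M^i\big|\le C\eps .
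\]
The weights are known at time $t_0$. Hence, by It\^o's isometry and \eqref{schur},
\[
\EE\Big(L^{-d}\sum_iY^iM^i\Big)^2=2L^{-2d}\,\EE\int\sum_j\Big|\sum_iY^iU^i_j\Big|^2dt\le e^{CK}L^{-d}\to0 .
\]
Letting $\eps\to0$ proves \eqref{step}.

Now let $\Psi(X)=h_1(X(s_1))\cdots h_m(X(s_m))$ with $s_1<\dots<s_m$ and continuous functions $|h_j|\le1$. We apply \eqref{step} on $[s_{m-1},s_m]$, with the first $m-1$ factors included in the weights. This removes the last factor and replaces $h_{m-1}$ by $h_{m-1}P_{s_{m-1},s_m}h_m$. Repeating the step down to time zero proves \eqref{main} for such $\Psi$.

The linear span of these functions is an algebra which separates points. The measures $\EE^*1_{\{X_i\in\,\cdot\,\}}$ are tight by Lemma \ref{lemKV}, and so is the family $(\mathbf P_y)_{y\in\T}$. So the Stone--Weierstrass theorem gives \eqref{main} for all bounded continuous $\Psi$.

For (i), take $Y^i=1$ and use Corollary \ref{corlln} at time zero. Part (ii) follows from (i), since sampling $k$ particles with and without replacement differ in total variation by $O(k^2/N)$. For (iii), let $Y^i$ be the sign of the difference in question, and condition on the initial positions in \eqref{main}.
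\end{proof}

\begin{remark}
\begin{enumerate}
\item[(i)] Weights $Y^i\in\{0,1\}$ colour an arbitrary set of particles at time zero. If the coloured particles have a macroscopic profile initially, then by \eqref{main} they have one at all times. This profile $\rho^c$ is the weak solution of
\[
\partial_t\rho^c=\Div\Big(\rho\,S\,\nabla\frac{\rho^c}\rho+\frac{\rho^c}\rho\,\nabla P(\rho)\Big).
\]
It is the counterpart for \eqref{sde} of the equation found in \cite{Qu92} for the exclusion process.
\item[(ii)] As in \cite{Re94}, the theorem concerns all but a vanishing fraction of the particles. It makes no claim about one particle placed at a prescribed point.
\item[(iii)] For a singular potential such as the Lennard--Jones potential, the field $e^Wb$ is not square integrable, and Lemma \ref{lemcrowd} does not control the forces. The extension to the class of potentials of \cite{FG11} remains open.
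\end{enumerate}
\end{remark}

\end{document}
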